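# Beyond the exponent 2/3 in the hyperbolic circle problem and the additive divisor problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a power saving over Selberg's error term $O(X^{2/3})$ in the hyperbolic circle problem, for congruence groups and pairs of CM points with the same field. The same argument gives a power saving over the exponent $2/3$ in the binary additive divisor problem and in its analogue for holomorphic cusp forms.

## 1. Introduction

### 1.1. Previous results

Let $\Gamma\subset SL_2(\mathbb R)$ be a cofinite Fuchsian group containing $-1$. For $z,w\in\mathbb H$ put
$$N(X;z,w)=\#\{\gamma\in\Gamma/\{\pm1\}:\ 2\cosh \operatorname{dist}(z,\gamma w)\le X\}.$$
The main term of this count is
$$\mathcal M(X;z,w)=\sqrt\pi\sum_{1/2<s_j\le1}\frac{\Gamma(s_j-\frac12)}{\Gamma(s_j+1)}u_j(z)\overline{u_j(w)}X^{s_j},$$
where the $u_j$ are orthonormal Laplace eigenfunctions with eigenvalues $s_j(1-s_j)=\frac14+t_j^2$. For $SL_2(\mathbb Z)$ it equals $3X$.

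Selberg proved $N-\mathcal M\ll X^{2/3}$ [Iw, Theorem 12.1]. The conjectured exponent is $1/2+\varepsilon$. The known improvements are as follows.

- For $SL_2(\mathbb Z)$ and Heegner points of different squarefree discriminants, Chatzakos, Cherubini, Lester and Risager [CCLR] obtained $X^{2/3}(\log X)^{-1/6}$.
- For $SL_2(\mathbb Z)$ and $z=w$, the exponent is $7/12+\varepsilon$ on average over $z$ (Petridis–Risager [PR]) and $9/14+\varepsilon$ in mean square over $z$ (Biró [Bi]).
- For cocompact groups, Chatzakos and Dimakis [CD] obtained $1/2+\varepsilon$ for almost every pair $(z,w)$. Their theorem does not identify any such pair.

To my knowledge, the exponent $2/3$ has not been lowered for any specified group and pair of points.

The same exponent is the record in the binary additive divisor problem. Let $\tau$ be the divisor function and fix $h\ge1$. Deshouillers and Iwaniec [DI] proved in 1982 that
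$$\sum_{n\le X}\tau(n)\tau(n+h)=XP_h(\log X)+O(X^{2/3+\varepsilon}),$$
where $P_h$ is Estermann's quadratic polynomial. See [Mo] for a version uniform in $h$. For Hecke eigenvalues of cusp forms the corresponding bound is again $O(X^{2/3+\varepsilon})$; see Jutila [J3].

### 1.2. New results

Throughout, $\delta=1/6000$. Implied constants may depend on $\varepsilon$ and on all fixed data, such as $\Gamma,z,w,h$.

Let $\mathsf B\subset M_2(\mathbb R)$ be an indefinite quaternion algebra over $\mathbb Q$, possibly $M_2(\mathbb Q)$. Let $\mathsf B^+$ be its group of elements of positive determinant. A *CM point* is a point of $\mathbb H$ fixed by a non-scalar element of $\mathsf B^+$.

**Theorem 1.** *Let $\Gamma\ni-1$ be a congruence subgroup of the norm-one group of an order $\mathcal O\subset\mathsf B$. If $z$ is a CM point and $w\in\mathsf B^+z$, then*
$$N(X;z,w)=\mathcal M(X;z,w)+O(X^{2/3-\delta+\varepsilon}).$$
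*In particular, for $\Gamma=SL_2(\mathbb Z)$ and any $z,w\in\mathbb H$ in the same imaginary quadratic field,*
$$N(X;z,w)=3X+O(X^{2/3-\delta+\varepsilon}).$$

Let $r(n)$ count representations of $n$ as a sum of two squares. Taking the theta group and $z=w=i$, as in [Iw, Chapter 12], gives
$$\sum_{n\le X}r(n)r(n+1)=8X+O(X^{2/3-\delta+\varepsilon}).$$

**Theorem 2.** *Fix $h\ge1$. Let $\lambda_f(n)$ be the normalised Hecke eigenvalues of a holomorphic cuspidal eigenform for $SL_2(\mathbb Z)$. Then*
$$\sum_{n\le X}\tau(n)\tau(n+h)=XP_h(\log X)+O(X^{2/3-\delta+\varepsilon}),$$
$$\sum_{n\le X}\lambda_f(n)\lambda_f(n+h)\ll X^{2/3-\delta+\varepsilon}.$$

**Corollary 3.** *Let $\Gamma=SL_2(\mathbb Z)$ and let $z,w$ lie in the same imaginary quadratic field. Fix $v\in C_c^\infty(-1,1)$ and put $\tilde v(t)=\int v(r)e^{irt}dr$. For $X\ge10$ and $T\ge1$ let $\mathsf h(t)=\tilde v(t/T)X^{it}+\tilde v(-t/T)X^{-it}$. Then*
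$$\sum_{t_j>0}\mathsf h(t_j)u_j(z)\overline{u_j(w)}+\frac1{4\pi}\int_{\mathbb R}\mathsf h(t)E(z,\tfrac12+it)\overline{E(w,\tfrac12+it)}\,dt\ll T^{3/2}X^{1/6-\delta+\varepsilon}.$$

At the critical frequency $T=X^{1/3}$ this is $T^{2-3\delta+\varepsilon}$, while the trivial bound is $T^2$.

I have not optimised $\delta$. The method does not treat non-CM points, or CM points with different fields.

### 1.3. The method

The reduction to a short sum is in the spirit of Balkanova and Frolenkov [BF]. To bound a spectral moment of $L$-functions weighted by $X^{it_j}$, with $t_j\asymp T$, they keep the oscillation and pass to the arithmetic side. There the moment becomes a sum concentrated in a window of relative length $1/T$. They use the resulting bound in the range of $T$ where older estimates are too weak.

The analogous moment here is the one in Corollary 3. For example, $|u_j(i)|^2$ is proportional to $L(\frac12,u_j)L(\frac12,u_j\otimes\chi_{-4})/L(1,\operatorname{sym}^2u_j)$. The arithmetic side is a shifted convolution sum in a window of length $H=X/T$, and $X^{it_j}$ turns into the factor $e(n/H)$. We work directly with this sum (Proposition 4).

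In [BF] the window is estimated term by term. Here that would only recover $2/3$, so we need cancellation inside the window. It comes in three steps.

1. The factor $e(n/H)$ removes the major arcs. This lets us use Jutila's circle method [J2] with factorable moduli, a choice also made by Munshi [Mu] in another problem.
2. Voronoi summation leaves a sum over $(c,d)$ of a Kloosterman fraction times $A_1\overline{A_2}$, where each $A_i$ has Fourier support on a parabola. On a box of about $D^2$ points, $A_i$ essentially lies in a space of dimension about $D$.
3. Multiplication by the Kloosterman fraction, compressed to that space, has small operator norm for most boxes. We prove this with a fourth-power trace and Heath-Brown's $q$-analogue of van der Corput's method [HB].

The localisation in steps 2 and 3 is the main new ingredient.

Apart from classical tools, we use one input. If $\mathcal E(x)$ is any of the three error terms in Theorems 1 and 2, then
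$$\int_X^{2X}|\mathcal E(x)|^2dx\ll X^{2+\varepsilon}.\tag{1.1}$$
This is due to Chamizo [Ch] for every cofinite $\Gamma$ and all $z,w$ (see also [Che]), to Ivić and Motohashi [IM] for $\tau$, and to Nordentoft, Petridis and Risager [NPR] for $\lambda_f$.

**Notation.** We write $e(x)=e^{2\pi ix}$. The number $\varepsilon>0$ is fixed and sufficiently small, and $X$ is large. The notation $A\lesssim B$ means $A\ll X^{O(\varepsilon)}B$, with an absolute constant in the exponent. *Negligible* means $O_A(X^{-A})$ for every $A$.

## 2. Reduction to an oscillating short sum

Call a sequence $\lambda(n)$ *admissible* if it is $\tau(n)$, or $\lambda_f(n)$, or
$$\#\{v\in v_0+\Lambda:\ q(v)=n\}.\tag{2.1}$$
In (2.1), $q$ is a positive definite integral quadratic form on $\mathbb Z^2$, the sublattice $\Lambda\subset\mathbb Z^2$ has finite index, and $v_0\in\mathbb Z^2$. Admissible sequences are real and $O(n^\varepsilon)$. For $\lambda_f$ this is Deligne's bound.

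Fix a real even Schwartz function $V$ with $V(0)=1$ and $\operatorname{supp}\widehat V\subset[-\frac14,\frac14]$.

**Proposition 4.** *Let $\lambda_1,\lambda_2$ be admissible and fix $h\ge1$. Uniformly for $1\le H\le X^{2/3+2\delta}$,*
$$\sum_{n\ge1}\lambda_1(n+h)\lambda_2(n)\,V\Big(\frac{n-X}H\Big)^2e\Big(\frac nH\Big)\lesssim X^{2/3-\delta}.$$

Sections 3–7 prove this. We first deduce the results of §1.2.

**Lemma 5.** *Let $\mathcal D(x)$ be a finite linear combination of sums $\sum_{1\le n\le x}\lambda_1(n+h)\lambda_2(n)$ as above. Let $\mathcal M(x)$ be a finite linear combination of functions $x^s(\log x)^j$ with $0\le s\le1$. If $\mathcal E=\mathcal D-\mathcal M$ satisfies (1.1), then $\mathcal E(X)\lesssim X^{2/3-\delta}$.*

*Proof.* We may assume $X\in\mathbb Z+\frac12$. Put $Y=X^{2/3+2\delta}$ and $\phi(t)=V(t)^2\sin(2\pi t)/(\pi t)$. Then $\phi$ is an even Schwartz function, and $\int\phi=\int_{-1}^1\widehat{V^2}=1$. For $u\ne0$, the substitution $t=|u|/H$ gives
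$$\mathbf 1_{u<0}-\int_{u/Y}^\infty\phi(t)\,dt=-\frac1\pi\int_0^YV\Big(\frac uH\Big)^2\sin\Big(\frac{2\pi u}H\Big)\frac{dH}H.$$
Take $u=n-X$ and sum against the coefficients of $\mathcal D$. The range $H\le1$ contributes $\lesssim1$, since $|n-X|\ge\frac12$. Proposition 4 covers the rest, so
$$\mathcal D(X)-\int\mathcal D(X+Yt)\phi(t)\,dt\lesssim X^{2/3-\delta}.$$
The range $|Yt|>X/2$ is negligible. In the remaining range write $\mathcal D=\mathcal M+\mathcal E$. By Taylor's theorem, $\mathcal M$ contributes $\mathcal M(X)+O(Y^2X^{-1+\varepsilon})$. By Cauchy–Schwarz and (1.1), $\mathcal E$ contributes $\lesssim XY^{-1/2}=X^{2/3-\delta}$. ∎

Theorem 2 follows at once.

*Proof of Theorem 1.* Let $\mathsf B_1\subset\mathsf B$ be the quadratic field generated by a non-scalar element fixing $z$. Let $\mathsf B_2$ be its orthogonal complement for the form $\det$. After conjugating $z$ to $i$, their real spans consist of the matrices $\left(\begin{smallmatrix}a&b\\-b&a\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}c&d\\d&-c\end{smallmatrix}\right)$ respectively. Thus $q_1=\det|_{\mathsf B_1}$ and $q_2=-\det|_{\mathsf B_2}$ are positive definite. For $x=x_1+x_2\in\mathsf B^+$ we have
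$$\det x=q_1(x_1)-q_2(x_2),\qquad 2\cosh\operatorname{dist}(z,xz)=2+\frac{4q_2(x_2)}{\det x}.$$

Write $w=\sigma z$ with $\sigma\in\mathsf B^+$. Multiplying $\sigma$ by a positive integer, we may assume that $q_i$ is integral on the projection of $\mathcal O\sigma$ to $\mathsf B_i$. Then $h=\det\sigma$ is a positive integer.

If $\Gamma$ has level $\ell$, then $\Gamma\sigma$ is the set of elements of determinant $h$ in $(\Gamma+\ell\mathcal O)\sigma$. The latter set is a finite disjoint union of cosets of $\Lambda_1\oplus\Lambda_2$, where $\Lambda_i=\ell\mathcal O\sigma\cap\mathsf B_i$. Therefore
$$N(2+4x/h;z,w)=\frac12\sum_{(\lambda_1,\lambda_2)}\ \sum_{1\le n\le x}\lambda_1(n+h)\lambda_2(n)+O(1),$$
with finitely many pairs of sequences of type (2.1). Now apply (1.1) and Lemma 5. ∎

*Proof of Corollary 3.* Define $F(2\cosh r)=Tv(T(|r|-\log X))$. The point-pair invariant with Selberg transform $\mathsf h$ is $k(2\cosh\operatorname{dist})$, where
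$$k(x)=-\frac1\pi\int_0^\infty F'(x+s)s^{-1/2}ds.$$
Put $H=X/T$. Then $F^{(j)}\ll TH^{-j}$, and $F$ is supported within $O(H)$ of $x_0=X+X^{-1}$. Integrating by parts twice when $x$ is away from this support gives
$$k'(x)\ll TH^{-3/2}(1+|x-x_0|/H)^{-5/2}.$$
So $\int|k'|\ll T^{3/2}X^{-1/2}$, and $k$ is supported in $x\ll X$. By Theorem 1, the geometric side of the pre-trace formula [Iw, Theorem 7.4] is
$$-\int_2^\infty N(x;z,w)k'(x)\,dx=3\int_2^\infty k(x)\,dx+O(T^{3/2}X^{1/6-\delta+\varepsilon}).$$
The first term on the right is exactly the contribution of the constant eigenfunction. ∎

## 3. Preliminaries

### 3.1. Parameters

Proposition 4 is trivial for $H\le X^{2/3-\delta}$. So let $H=X^{2/3+\theta}$ with $-\delta\le\theta\le2\delta$, and put
$$T=\frac XH=X^{1/3-\theta},\quad Q=X^{1/3+2\delta+\theta},\quad M=X^{1/3+4\delta+5\varepsilon},\quad D=X^{10\delta-2\theta}.\tag{3.1}$$
These satisfy
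$$T\le Q\le M\le DQ,\qquad Q\ge\max(H^{1/2},X^{1/3}),\qquad \frac{H^{3/2}+X}Q\ll X^{2/3-\delta}.\tag{3.2}$$

Let $\omega$ be a real smooth function supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put
$$g(x)=V\Big(\frac{x-X}H\Big)\omega\Big(\frac{x-X}{HX^\varepsilon}\Big),\qquad S_i(\alpha)=\sum_n\lambda_i(n)g(n)e(n\alpha),$$
$$G(\alpha)=S_1(\alpha+1/H)\overline{S_2(\alpha)}=\sum_kR(k)e(k\alpha).$$
Then $g^{(j)}\ll H^{-j}$, and $R(k)=0$ unless $|k|\le2HX^\varepsilon$. The sum in Proposition 4 differs from $e(-h/H)R(h)$ by $\lesssim1$. It therefore suffices to prove
$$R(h)\lesssim X^{2/3-\delta}.\tag{3.3}$$

### 3.2. Voronoi summation

**Lemma 6.** *There is an integer $L\ge1$, depending only on $\lambda_1,\lambda_2$, with the following property. Let $1\le C\le Q$, and let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ with $C\le c\le4C$. Let $|\eta|\le H^{-1/2}$ and $\beta\in\{\eta/c,\ \eta/c+1/H\}$. Put*
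$$\Delta=X^{2\varepsilon}\Big(\frac{C\sqrt X}H+\frac1{\sqrt T}\Big),\qquad \mathcal I=\big\{m\ge1:\ \big|\sqrt{m/L}-|\eta|\sqrt X\big|\le\Delta\big\}.$$
*Then $\mathcal I\subset[1,M]$, and $S_i(a/c+\beta)=S_i^0+S_i^*+O(X^{1/5})$, where:*

*(a) $S_i^0\lesssim H/C$, and $S_i^0$ is negligible unless $|\beta|\le1/(4H)$;*

*(b) for certain $\lambda^\pm_{i,\gamma}(m)\ll m^\varepsilon$, which depend on $\gamma$ only modulo $L$,*
$$S_i^*=\frac1{\sqrt c}\sum_\pm\int\frac{g(x)e(\beta x)}{x^{1/4}}\sum_{m\in\mathcal I}\frac{\lambda^\pm_{i,\gamma}(m)}{m^{1/4}}\,e\Big(-\frac{dm}{Lc}\pm\frac{2\sqrt{mx/L}}c\Big)dx.$$

*Proof.* Drop the index $i$ and put $F(x)=g(x)e(\beta x)$. We first show that, up to a negligible error,
$$\sum_n\lambda(n)e\Big(\frac{an}c\Big)F(n)=\frac1c\int F(x)\mu_\gamma(x)\,dx+\frac1c\sum_{m\ge1}\lambda_\gamma(m)e\Big(-\frac{dm}{Lc}\Big)\int F(x)\mathcal J\Big(\frac{4\pi}c\sqrt{\frac{mx}L}\Big)dx.\tag{3.4}$$

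For $\tau$ and $\lambda_f$ this is the classical Voronoi formula [J1, Chapter 1]. Any $L$ works, with $\lambda_\gamma(m)=\lambda(m/L)$ if $L\mid m$ and $0$ otherwise. For $\tau$ we have $\mathcal J=-2\pi Y_0$ and $\mu_\gamma(x)=\log(x/c^2)+2\gamma_0$, where $\gamma_0$ is Euler's constant. The $K_0$-terms are negligible because $\sqrt x/c\ge X^{1/7}$. For $f$ of weight $k$ we have $\mathcal J=2\pi i^kJ_{k-1}$ and $\mu_\gamma=0$.

For (2.1), let $\Theta(u)=\sum_{n\ge0}\lambda(n)e(nu)$, and let $L$ be a multiple of the level of the even lattice $(\Lambda,q)$. By the Hecke–Schoeneberg transformation law [Eb, Chapter 3], $\Theta|_1\gamma$ depends only on $\gamma$ modulo $L$. It is a linear combination of theta series of cosets of $\Lambda$ in its dual lattice. Hence $\Theta|_1\gamma(u)=\sum_{m\ge0}\lambda_\gamma(m)e(mu/L)$ with $\lambda_\gamma(m)\ll(1+m)^\varepsilon$, and
$$\Theta\Big(\frac ac+u\Big)=-\frac1{cu}\sum_{m\ge0}\lambda_\gamma(m)\,e\Big(-\frac{dm}{Lc}-\frac m{Lc^2u}\Big).$$
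For any Schwartz function $F$ on $[0,\infty)$, Poisson summation on the cosets of $c\Lambda$ expresses the left side of (3.4) as
$$\sum_{m\ge0}k_m\int_0^\infty F(x)J_0\big(4\pi\sqrt{mx/L}/c\big)\,dx,$$
with $k_m$ independent of $F$. To identify $k_m$, take $F(x)=e(ux)$ with $\operatorname{Im}u>0$ and use $\int_0^\infty e^{-sx}J_0(2\sqrt{yx})\,dx=s^{-1}e^{-y/s}$. This gives (3.4) with $\mathcal J=2\pi iJ_0$ and $\mu_\gamma=2\pi i\lambda_\gamma(0)$.

Let $S^0$ be the first term on the right of (3.4). Clearly $S^0\lesssim H/C$. For the rest of (a), expand $\mu_\gamma$ about $X$ to high order and then remove $\omega$. Both steps have negligible cost. The resulting integrals $\int V(u)u^je(\beta Hu)\,du$ vanish when $|\beta H|>\frac14$.

For $y\ge1$ we have $\mathcal J(y)=\sum_\pm e^{\pm iy}\mathcal J_\pm(y)$, where $\mathcal J_\pm^{(j)}(y)\ll y^{-1/2-j}$ and $\mathcal J_\pm(y)=\mathrm{const}\cdot y^{-1/2}+O(y^{-3/2})$. The phase in the $m$-th integral is $\varphi(x)=\beta x\pm2\sqrt{mx/L}/c$. On the support of $g$,
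$$|c\beta|\sqrt x=|\eta|\sqrt X+O(X^{-\varepsilon}\Delta).$$
Suppose $\Delta_m:=\big|\sqrt{m/L}-|\eta|\sqrt X\big|>\Delta$. Then $|\varphi'|\gg\Delta_m/(C\sqrt X)$. Also $\sqrt m/T\ll\Delta_m$, so $\varphi^{(j)}\ll|\varphi'|H^{1-j}$ for $j\ge2$. Each integration by parts therefore gains a factor $C\sqrt X/(H\Delta_m)\le X^{-2\varepsilon}\Delta/\Delta_m$. Thus the terms $m\notin\mathcal I$ are negligible in total.

If $m\in\mathcal I$, then $m\ll\eta^2X+\Delta^2$, so $m\le M$. For these $m$, replacing $\mathcal J_\pm$ by its leading term costs
$$\lesssim HC^{1/2}X^{-3/4}M^{1/4}\lesssim X^{1/6+5\delta},$$
which is $O(X^{1/5})$. ∎

### 3.3. Two elementary lemmas

**Lemma 7.** *Suppose $F\in L^2(\mathbb R)$ has Fourier support in an interval of length $A$, and the points $y_j$ are $s$-separated. Then $\sum_j|F(y_j)|^2\ll(s^{-1}+A)\|F\|_2^2$.*

*Proof.* After a modulation, $\|F'\|_2\ll A\|F\|_2$. Sum Gallagher's inequality $|F(y_j)|^2\le\int_{|y-y_j|\le s/2}(s^{-1}|F|^2+2|FF'|)$ over $j$. ∎

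**Lemma 8.** *Let $I\subset[1,2P]$ consist of $U\ge1$ consecutive integers. The number of $(m_1,\dots,m_4)\in I^4$ with*
$$m_1+m_2=m_3+m_4,\qquad|\sqrt{m_1}+\sqrt{m_2}-\sqrt{m_3}-\sqrt{m_4}|\le\vartheta$$
*is $\ll U^2+\vartheta UP^{3/2}\log 2U$.*

*Proof.* The conditions give $|\sqrt{m_1m_2}-\sqrt{m_3m_4}|\ll\vartheta\sqrt P$. Hence
$$|(m_1-m_3)(m_2-m_3)|=|m_1m_2-m_3m_4|\ll\vartheta P^{3/2}.$$
The product vanishes for $O(U^2)$ quadruples. Otherwise there are $U$ choices of $m_3$ and $O(\vartheta P^{3/2}\log2U)$ choices of the two factors. ∎

## 4. The mean square over shifts

**Proposition 9.** $\displaystyle\sum_k|R(k)|^2=\int_0^1|G(\alpha)|^2d\alpha\lesssim H^2+\frac{X^2}H.$

*Proof.* By Dirichlet's theorem, $\mathbb R/\mathbb Z$ is covered by the arcs $\alpha=(a+\eta)/c$, where $c\le H^{1/2}$, $a$ is a reduced residue modulo $c$, and $|\eta|\le H^{-1/2}$. Complete each $(a,c)$ to a matrix $\gamma$ with $0\le d<c$. It suffices to treat the arcs with $C\le c<2C$ and with $\gamma$ in one class modulo $L$. On them $d\alpha\le d\eta/C$.

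Apply Lemma 6 to $S_1$ with $\beta=\eta/c+1/H$, and to $S_2$ with $\beta=\eta/c$. These two values of $\beta$ differ by $1/H$, so $S_1^0\overline{S_2^0}$ is negligible. This is where the oscillating factor $e(n/H)$ is used.

Put $S_i'=S_i-S_i^0$. For fixed $\eta$, split $\mathcal I$ into the sets $\mathcal I_P=\mathcal I\cap[P,2P)$, with $P$ a power of $2$. Since $C\le H^{1/2}$, only $P\lesssim T$ occur. For $k=2,4$, Hölder's inequality gives
$$\sum_{c,a}|S_i'|^k\lesssim C^2X^{k/5}+\sum_P\Big(\frac H{C^{1/2}(PX)^{1/4}}\Big)^kB_k(P),\tag{4.1}$$
where
$$B_k(P)=\sup_{|b_m|\le1,\ |\kappa|\asymp\sqrt X}\ \sum_{C\le c<2C}\ \sum_{d\bmod Lc}\Big|\sum_{m\in\mathcal I_P}b_m\,e\Big(-\frac{dm}{Lc}+\frac{\kappa\sqrt m}c\Big)\Big|^k.$$

*The terms $S_1^0\overline{S_2'}$ and $S_1'\overline{S_2^0}$.* These are negligible unless $|\eta|\ll C/H$. In that range only $P\lesssim C^2X/H^2$ occur. Orthogonality in $d$ gives $B_2(P)\ll C(C+P)P$. So their contribution is
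$$\lesssim\frac1H\cdot\frac{H^2}{C^2}\Big(C^2X^{2/5}+\max_P\frac{H^2(C+P)\sqrt P}{\sqrt X}\Big)\lesssim H^2+CX.$$
This is acceptable, because $CX\le H^{1/2}X\le H^2+X^2/H$.

*The term $S_1'\overline{S_2'}$.* It suffices to integrate (4.1), with $k=4$, against $d\eta/C$. The first term contributes $O(X^{4/5})$. Fix $P$ and let $U=\#\mathcal I_P$, which depends on $\eta$.

First consider the $\eta$ with $1\le U\le X^{1/30}$. They satisfy $|\eta|\ll(\sqrt P+\Delta)/\sqrt X$, and $\Delta\le C$. The trivial bound $B_4(P)\ll C^2U^4$ shows that they contribute
$$\ll H^4X^{-3/2+2/15}\ll H^2.$$

Now suppose $U>X^{1/30}$. Then $U\ll\Delta\sqrt P\lesssim\Delta\sqrt T$, so the first term in the definition of $\Delta$ dominates. Thus
$$\Delta\lesssim\frac{C\sqrt X}H,\qquad U\lesssim U_0:=\frac{C\sqrt{PX}}H\lesssim\frac{CX}{H^{3/2}}.$$
The square of the inner sum in $B_4(P)$ is $\sum_se(-ds/(Lc))F_s(1/c)$, where
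$$F_s(y)=\sum_{m_1+m_2=s}b_{m_1}b_{m_2}\,e\big(\kappa(\sqrt{m_1}+\sqrt{m_2})y\big).$$
By orthogonality, the sum over $d$ is $\ll(C+U)\sum_s|F_s(1/c)|^2$.

Fix a Schwartz function $\psi_0$ with compact Fourier support and $\psi_0\ge1$ on $[0,1]$. The frequencies of $F_s$ lie in an interval of length $O(\Delta\sqrt X)$, and the points $1/c$ are $\gg C^{-2}$ apart. Lemma 7, applied to $F_s(y)\psi_0(Cy)$, gives
$$\sum_c|F_s(1/c)|^2\ll(C^2+\Delta\sqrt X)\int|F_s(y)\psi_0(Cy)|^2dy.$$
Expand the integrals, sum over $s$, and apply Lemma 8 with $\vartheta\asymp C/\sqrt X$. Here $\vartheta P^{3/2}\asymp U_0P/T\lesssim U_0$, so the sum of the integrals is $\lesssim U_0^2/C$. Hence
$$B_4(P)\lesssim(C+U_0)(C+T)U_0^2\lesssim CH^{1/2}\Big(1+\frac X{H^{3/2}}\Big)^2\frac{C^2PX}{H^2}.$$
Multiplying by $H^4/(C^2PX)$ and by $\int d\eta/C\ll H^{-1/2}/C$ gives $\lesssim H^2+X^2/H$. ∎

## 5. The circle method

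Let $\mathcal C\subset(Q,4Q]$ be the set of products $rp$ of primes with
$$r\in(Q^{1/5},2Q^{1/5}],\qquad p\in(Q^{4/5},2Q^{4/5}],\qquad r\equiv p\equiv1\pmod L.$$
Let $\mathbb E$ denote the average over pairs $(c,a)$, where $c\in\mathcal C$ and $a$ is a reduced residue modulo $c$. By the prime number theorem for progressions, there are $\gg Q^2/\log^2Q$ such pairs.

For $k\ne0$, the Ramanujan sum modulo $c$ is at most $(c,k)$ in absolute value, and $\sum_{c\le4Q}(c,k)\le4Q\tau(|k|)$. So $\mathbb E\,e(ak/c)\lesssim Q^{-1}$ for $0<|k|\le X$. By Cauchy–Schwarz, Proposition 9 and (3.2),
$$R(h)-\mathbb E\Big[G\Big(\frac ac\Big)e\Big(-\frac{ah}c\Big)\Big]\lesssim\frac1Q\sum_k|R(k)|\lesssim\frac{H^{3/2}+X}Q\ll X^{2/3-\delta}.\tag{5.1}$$

Apply Lemma 6 with $C=Q$ and $\eta=0$. Then $S_i-S_i^*\lesssim H/Q$. The classical large sieve gives $\mathbb E|S_i|^2\lesssim(Q^2+H)H/Q^2\ll H$. Hence replacing $G$ by $S_1^*\overline{S_2^*}$ in (5.1) costs $\lesssim H^{3/2}/Q$, which is acceptable.

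We still have to choose the matrices $\gamma$. For each reduced residue $d$ modulo $c$, take $a\equiv-\overline{Ld}\pmod c$ with $L\mid a$, and let $\gamma$ have bottom row $(c,-Ld)$. Here the bar denotes the inverse modulo $c$. Then $a$ runs over the reduced residues modulo $c$, and $\gamma\equiv\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\pmod L$. So the coefficients $\lambda^\pm_{i,\gamma}(m)$ do not depend on $(c,d)$.

Put
$$W(c,d)=\frac Qc\,e\Big(\frac{h\overline{Ld}}c\Big)\ \text{ if }(c,d)=1,\qquad W(c,d)=0\ \text{ otherwise}.$$
Take the two $x$-integrals from Lemma 6(b) outside the average. Since $H/(Q\sqrt X)\lesssim M^{-1/2}$, we obtain
$$R(h)\lesssim X^{2/3-\delta}+\frac{H^2}{Q^3\sqrt X}\sup|\Sigma|\lesssim X^{2/3-\delta}+H\,\frac{\sup|\Sigma|}{Q^2M^{1/2}}.\tag{5.2}$$
Here
$$\Sigma=\sum_{c\in\mathcal C}\ \sum_{d\bmod c}W(c,d)\,A_1\Big(\frac dc,\frac1c\Big)\overline{A_2\Big(\frac dc,\frac1c\Big)},\qquad A_i(x,y)=\sum_{m\le M}b_i(m)\,e(mx+\kappa_i\sqrt m\,y),$$
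and the supremum is over all coefficients $|b_i(m)|\le m^{-1/4}$ and all real $\kappa_i$ with $|\kappa_i|\asymp\sqrt X$.

**Proposition 10.** *Uniformly in these data, $\Sigma\lesssim Q^2M^{1/2}X^{-\delta-\theta}$.*

Since $HX^{-\delta-\theta}=X^{2/3-\delta}$, this proposition and (5.2) imply (3.3). The last two sections prove it.

## 6. Four-point correlations of Kloosterman fractions

Call a quadruple $(x_1,x_2,x_3,x_4)$ *paired* if $(x_1,x_3)=(x_2,x_4)$ or $(x_1,x_3)=(x_4,x_2)$.

**Lemma 11.** *Let $c_i\in\mathcal C$ and $j_i\in\mathbb Z$ for $1\le i\le4$. Suppose that all $|c_i-c_k|$ and $|j_i-j_k|$ are less than $Q^{1/5}$, and that the quadruple of pairs $(c_i,j_i)$ is not paired. Then, for every interval $I$ of length at most $4Q$,*
$$\sum_{d\in I}W(c_1,d+j_1)\overline{W(c_2,d+j_2)}\,W(c_3,d+j_3)\overline{W(c_4,d+j_4)}\ll Q^{39/40}\log Q.$$

*Proof.* Modulo a prime $\ell$, use the convention $\bar0=0$. Say that a function has *type $\nu$ modulo $\ell$* if it is of the form
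$$F_\ell(d)=e\Big(\frac1\ell\sum_{j\in\mathbb F_\ell}a(j)\,\overline{d+j}\Big),$$
where $a:\mathbb F_\ell\to\mathbb F_\ell$ is not identically zero and is supported on at most $\nu$ points. For $\nu\le32<\ell$, such functions have two properties.

(i) $\sum_{d\bmod\ell}F_\ell(d)e(bd/\ell)\ll\sqrt\ell$ for every $b$. This is Weil's bound [We], applied to a rational function of bounded degree that has a simple pole.

(ii) If $\ell\nmid s$, then $F_\ell(d+s)\overline{F_\ell(d)}$ has type $2\nu$. Indeed, its coefficient function is $a(j-s)-a(j)$. This vanishes identically only if $a$ is constant, and $a$ is not.

All prime factors of the $c_i$ exceed $Q^{1/5}$. So distinct $c_i$ are coprime, and distinct $j_i$ stay distinct modulo each of these primes. Discard the constant factors $Q/c_i\le1$, and factor each Kloosterman fraction by the Chinese remainder theorem.

Apart from $O(Q^{4/5})$ values of $d$, the summand is then a product over the distinct moduli $c$ and the primes $\ell\mid c$ of
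$$e\Big(\frac{u_\ell}\ell\sum_{i:\,c_i=c}(-1)^{i+1}\,\overline{d+j_i}\Big),\qquad u_\ell\equiv h\,\overline{Lc/\ell}\not\equiv0\pmod\ell.$$
For each $c$, either the terms cancel in pairs and both factors equal $1$, or both factors have type $4$. The second case occurs for at least one $c$, because the quadruple is not paired. List these moduli as $r_0p_0,\dots,r_kp_k$, where $0\le k\le3$.

Let $F$ be any function with $|F|\le1$, and let $p\le2Q^{4/5}$. Averaging over the shifts $\nu p$ with $1\le\nu\le Q^{1/5}$ and applying Cauchy–Schwarz gives van der Corput's inequality
$$\Big|\frac1Q\sum_{d\in I}F(d)\Big|^2\ll Q^{-1/5}+\max_{1\le\nu<Q^{1/5}}\Big|\frac1Q\sum_{d\in I\cap(I-\nu p)}F(d+\nu p)\overline{F(d)}\Big|.\tag{6.1}$$
Apply this successively with $p=p_1,\dots,p_k$. Each step removes the factor modulo $p$. The shift $\nu p$ is nonzero modulo every other prime present, so (ii) applies to all the other factors.

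We end with a product of functions of type $32$ modulo the prime factors of $q=p_0r_0\cdots r_k$, and $Q\le q\ll Q^{8/5}$. By (i), the Chinese remainder theorem and completion, its sum over an interval of length at most $4Q$ is
$$\ll\sqrt q\log q\ll Q\cdot Q^{-1/5}\log Q.$$
Going back through at most three uses of (6.1) gives the bound $Q\,(Q^{-1/5}\log Q)^{1/8}$. ∎

## 7. Proof of Proposition 10

### 7.1. Rescaling

For $c\in\mathcal C$ and real $d,t$, put
$$\mathbf p(c,d)=\Big(\frac{Md}{Dc},\ \frac{TQ}{Dc}\Big),\qquad\mathcal P_t=\{\mathbf p(c,t+j):\ c\in\mathcal C,\ j\in\mathbb Z\}.$$
Regard $W$ as a function on $\mathcal P_0$. Define
$$\mathbf A_i(u_1,u_2)=A_i\Big(\frac{Du_1}M,\frac{Du_2}{TQ}\Big),$$
so that $\mathbf A_i(\mathbf p(c,d))=A_i(d/c,1/c)$. The set $\mathcal P_0$ and the functions $W,\mathbf A_i$ are invariant under translation by $(M/D,0)$.

The frequencies of $\mathbf A_i$ lie on the arc
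$$\{(\xi_1,\,s_i\sqrt{D\xi_1}):\ 0\le\xi_1\le D\},\qquad s_i=\frac{\kappa_i\sqrt M}{TQ}\lesssim1.$$
Let $\Xi$ be the Minkowski sum of $[-1,1]^2$ and the union of these two arcs. Put
$$K(\mathbf u)=\int_\Xi e(\xi\cdot\mathbf u)\,d\xi,\qquad K^*=|K|+D^{-1}|\partial_1K|.$$
The function $K^*$ is even.

The vertical section of $\Xi$ at $\xi_1$ is empty unless $-1\le\xi_1\le D+1$, and it has measure $\lesssim\sqrt{D/(1+|\xi_1|)}$. Integrating this bound, and using Plancherel in the first variable, gives
$$K(0)\lesssim D,\qquad\sup_{u_2}\int K^*(u_1,u_2)^2\,du_1\lesssim D.\tag{7.1}$$

Put $\rho=DQ/T=X^{12\delta}$. A square of side $4$ meets $O(\rho)$ of the horizontal rows of $\mathcal P_t$. Within a row, the spacing is $\asymp M/(DQ)$, which lies between $1/D$ and $1$ by (3.2). Apply Lemma 7 on each row to $K$ and to $D^{-1}\partial_1K$. Uniformly in $t$ and $\mathbf u$, we get
$$\sum_{\substack{\mathbf p\in\mathcal P_t\\|\mathbf p-\mathbf u|_\infty\le2}}1\ll\frac{\rho DQ}M,\qquad\sum_{\substack{\mathbf p\in\mathcal P_t\\|\mathbf p-\mathbf u|_\infty\le2}}K^*(\mathbf p-\mathbf u)^2\lesssim\rho D^2.\tag{7.2}$$

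### 7.2. Localisation

Fix a real Schwartz function $\psi$ on $\mathbb R^2$ with $\psi(0)\ne0$ and $\operatorname{supp}\widehat\psi\subset[-1,1]^2$. Fix a real smooth $\chi$ supported in $[-1,1]^2$ with $\int\chi\psi^2=1$. For $\mathbf y\in\mathbb R^2$ put
$$F_{i,\mathbf y}(\mathbf u)=\mathbf A_i(\mathbf u)\psi(\mathbf u-\mathbf y).$$
This function has Fourier support in $\Xi$. Let $\mathcal R=[0,M/D]\times[0,2T/D]$. By periodicity,
$$\Sigma=\int_{\mathcal R}\Sigma_{\mathbf y}\,d\mathbf y,\qquad\Sigma_{\mathbf y}=\sum_{\mathbf p\in\mathcal P_0}W(\mathbf p)\chi(\mathbf p-\mathbf y)F_{1,\mathbf y}(\mathbf p)\overline{F_{2,\mathbf y}(\mathbf p)}.$$

By Fourier inversion,
$$\Sigma_{\mathbf y}=\iint_{\Xi\times\Xi}k_{\mathbf y}(\xi,\xi')\,\widehat F_{1,\mathbf y}(\xi)\overline{\widehat F_{2,\mathbf y}(\xi')}\,d\xi\,d\xi',$$
where
$$k_{\mathbf y}(\xi,\xi')=\sum_{\mathbf p\in\mathcal P_0}W(\mathbf p)\chi(\mathbf p-\mathbf y)\,e((\xi-\xi')\cdot\mathbf p).$$
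Let $\mathsf K_{\mathbf y}$ be the finite-rank operator on $L^2(\Xi)$ with this kernel. The fourth power of its norm is at most $\mathcal T_{\mathbf y}=\operatorname{tr}\big((\mathsf K_{\mathbf y}\mathsf K_{\mathbf y}^*)^2\big)$. With $\mathbf p_5=\mathbf p_1$, this trace is
$$\mathcal T_{\mathbf y}=\sum_{\mathbf p_1,\dots,\mathbf p_4\in\mathcal P_0}W(\mathbf p_1)\overline{W(\mathbf p_2)}\,W(\mathbf p_3)\overline{W(\mathbf p_4)}\prod_{i=1}^4\chi(\mathbf p_i-\mathbf y)K(\mathbf p_{i+1}-\mathbf p_i).$$
It does not involve the coefficients $b_i(m)$. Put $\mathcal T=\int_{\mathcal R}\mathcal T_{\mathbf y}\,d\mathbf y$. Hölder's inequality gives
$$|\Sigma|^4\le\Big(\int_{\mathcal R}\|F_{1,\mathbf y}\|_2^2\,d\mathbf y\Big)^2\Big(\int_{\mathcal R}\|F_{2,\mathbf y}\|_2^4\,d\mathbf y\Big)\,\mathcal T.\tag{7.3}$$

For $k=2,4$, Jensen's inequality gives
$$\int_{\mathcal R}\|F_{i,\mathbf y}\|_2^k\,d\mathbf y\ll\sup_{\mathbf v}\int_{\mathcal R+\mathbf v}|\mathbf A_i|^k.$$
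For $k=2$, orthogonality in $u_1$ bounds this by $O(|\mathcal R|M^{1/2})$.

For $k=4$, split $m$ into dyadic ranges $[P,2P)$ and use orthogonality in $u_1$. Majorise the $u_2$-interval by a nonnegative function with integral $O(T/D)$ and Fourier support in $[-D/T,D/T]$. Lemma 8, with $\vartheta\asymp Q/\sqrt X$, then gives the bound
$$\lesssim|\mathcal R|\max_{P\le M}\Big(P+\frac{P^{3/2}Q}{\sqrt X}\Big)\ll|\mathcal R|\frac{M^2}T.$$
The last step uses $T\le M$ and $TQ\le\sqrt{MX}$. Since $|\mathcal R|=2MT/D^2$, inequality (7.3) becomes
$$\Big(\frac{|\Sigma|}{Q^2M^{1/2}}\Big)^4\lesssim\frac{M^4T^2}{D^6Q^8}\,\mathcal T.\tag{7.4}$$

### 7.3. The trace

Write $\mathbf p_i=\mathbf p(c_i,d_i)$. Unfolding the $\mathbf y$-integral gives
$$\mathcal T=\sum_{\substack{\mathbf p_1,\dots,\mathbf p_4\in\mathcal P_0\\0\le d_1<c_1}}W(\mathbf p_1)\overline{W(\mathbf p_2)}\,W(\mathbf p_3)\overline{W(\mathbf p_4)}\ \Phi(\mathbf p_1,\dots,\mathbf p_4),$$
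where
$$\Phi(\mathbf p_1,\dots,\mathbf p_4)=\prod_{i=1}^4K(\mathbf p_{i+1}-\mathbf p_i)\cdot\int_{\mathbb R^2}\prod_{i=1}^4\chi(\mathbf p_i-\mathbf y)\,d\mathbf y.$$
The function $\Phi$ depends only on the differences $\mathbf p_i-\mathbf p_k$. It vanishes unless all of them lie in $[-2,2]^2$.

*Paired quadruples.* For these, $\Phi\ll K(0)^2|K(\mathbf p_3-\mathbf p_1)|^2$. There are $O(Q^2)$ choices of $\mathbf p_1$. By (7.1) and (7.2), the paired quadruples contribute
$$\lesssim Q^2\cdot D^2\cdot\rho D^2=\frac{D^5Q^3}T.\tag{7.5}$$

*Unpaired quadruples.* Write $d_i=d+j_i$, with $j_1=0$ and $0\le d<c_1$. Whether the quadruple is paired depends only on the $(c_i,j_i)$. Fix these, and for real $t\in[0,c_1]$ put
$$\mathbf p_i(t)=\mathbf p(c_i,t+j_i),\qquad\Phi(t)=\Phi(\mathbf p_1(t),\dots,\mathbf p_4(t)).$$
We may assume that $\Phi(t)$ is not identically zero. Then
$$\Big|\frac1{c_i}-\frac1{c_k}\Big|\ll\frac D{TQ},\qquad|c_i-c_k|\ll\rho,\qquad|j_i|\ll\frac{DQ}M+\rho\ll\rho.$$
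Since $\rho=X^{12\delta}=o(Q^{1/5})$, Lemma 11 applies. By partial summation, the sum over $d$ is
$$\lesssim Q^{39/40}\Big(|\Phi(c_1)|+\int_0^{c_1}|\Phi'(t)|\,dt\Big).\tag{7.6}$$

The differences $\mathbf p_i(t)-\mathbf p_k(t)$ move horizontally with speed $O(M/(TQ))$. Therefore
$$|\Phi(t)|+\frac{TQ}{DM}|\Phi'(t)|\ll\prod_{i=1}^4K^*\big(\mathbf p_{i+1}(t)-\mathbf p_i(t)\big),\tag{7.7}$$
and the left side vanishes unless all the differences lie in $[-2,2]^2$.

Now fix $c_1$ and $t$, and sum (7.7) over $(c_i,j_i)$ for $i=2,3,4$. The points $\mathbf p_i(t)$ then run over $\mathcal P_t$. For fixed $\mathbf p_3(t)$, the sums over $\mathbf p_2(t)$ and over $\mathbf p_4(t)$ are each $\lesssim\rho D^2$, by Cauchy–Schwarz and (7.2). There are $O(\rho DQ/M)$ choices of $\mathbf p_3(t)$.

Insert this in (7.6) and sum over the $O(Q)$ values of $c_1$. The unpaired quadruples contribute
$$\lesssim Q\cdot Q^{39/40}\cdot\frac{DM}T\cdot\frac{\rho DQ}M\,(\rho D^2)^2=\frac{D^9Q^{6-1/40}}{T^4}.\tag{7.8}$$

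### 7.4. Conclusion

Combine (7.4), (7.5) and (7.8), and then use (3.1) and $Q\ge X^{1/3}$. This gives
$$\Big(\frac{|\Sigma|}{Q^2M^{1/2}}\Big)^4\lesssim\frac{M^4T}{DQ^5}+\frac{M^4D^3}{T^2Q^2}\,Q^{-1/40}\lesssim X^{-4\delta-4\theta}\big(1+X^{46\delta-2\theta-1/120}\big).$$
Finally,
$$46\delta-2\theta\le48\delta=\frac1{125}<\frac1{120}.$$
This proves Proposition 10. Proposition 4, Theorems 1 and 2, and Corollary 3 follow. ∎
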